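\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newtheorem*{theor}{Theorem}
\newtheorem*{lot}{Lemma on the trace}
\newtheorem*{lnf}{Lemma on the normal form}

\title[The remainder in Weyl's formula]{The Hardy--Landau lower bound for the
remainder in Weyl's formula for almost all metrics with an elliptic closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the remainder $R(\lambda)$ in Weyl's formula for smooth metrics whose
geodesic flow is not assumed to be integrable. For almost every metric on a closed
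surface that has an elliptic closed geodesic, we prove that
$R(\lambda)=\Omega_\pm(\lambda^{1/2-\eps})$ for all $\eps>0$. We also prove that, along
a sequence of energies, the variance of the number of eigenvalues in a window of length
$\lambda^{-\kappa}$, $0<\kappa<1$, is at least the Poisson value up to a factor
$\lambda^{-\eps}$. Thus fluctuations of the size known for flat and Liouville tori
survive almost every small perturbation. In dimension $n$ the exponent $1/2$ becomes
$(n-1)/2$, after any polynomial has been subtracted. On each closed surface there is a
$C^2$-open and dense set of metrics in which almost every metric either is Anosov or
satisfies these bounds. The proof continues the wave trace, at times far beyond the
Ehrenfest time, to complex values of a parameter of the metric.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}
Let $M$ be a closed connected manifold of dimension $n=d+1\ge2$ with a smooth metric
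$g$. The subject of this paper is the eigenvalue problem
\begin{equation}\label{1.1}
 -\Delta_g u=\lambda^2u
\end{equation}
and its counting function $N_g(\lambda)=\#\{j:\lambda_j\le\lambda\}$. By Weyl's formula,
\begin{equation}\label{1.2}
 N_g(\lambda)=c_n\operatorname{vol}(M,g)\,\lambda^n+R_g(\lambda),\qquad
 R_g(\lambda)=O(\lambda^{n-1})
\end{equation}
(see \cite{Ho}). The upper bound can be improved for typical metrics \cite{DG,CG}. We
ask how small the remainder of a typical metric can be.

Consider first surfaces. On the square torus $R_g$ is the error in the circle problem,
and $R_g=\Omega(\lambda^{1/2})$ by the theorem of Hardy and Landau \cite{Ha}. For a
Liouville metric
\begin{equation}\label{1.3}
 (f_1(x_1)+f_2(x_2))(dx_1^2+dx_2^2)
\end{equation}
on the torus, equation \eqref{1.1} separates into two periodic Sturm--Liouville
problems. Their asymptotics, obtained uniformly in the separation constant by Popov
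\cite{P1}, reduce the study of $N_g$ to a lattice point problem. Under genericity
conditions the remainder again has order $\lambda^{1/2}$ in the mean \cite{KMS,BKS}.
The dependence of $R_g$ on the geodesic flow, and its behaviour under deformations of
the metric, are discussed in \cite{P2,P3}.

To our knowledge, the power lower bounds proved so far on surfaces all come from an
exact degeneracy of the length spectrum. The degeneracy is either a continuous family
of closed geodesics (Sarnak \cite[Proposition 3.1]{Sa}; see \cite{EPT} for billiards)
or the large multiplicities on an arithmetic surface \cite{He}. An arbitrarily small
perturbation destroys both. The known lower bound on an open set of metrics is
logarithmic: Jakobson, Polterovich and Toth \cite{JPT} proved
$R_g=\Omega((\ln\lambda)^c)$ in negative curvature. In that case it is conjectured that
generically $R_g=O(\lambda^\eps)$.

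A typical perturbation of \eqref{1.3} is neither integrable nor ergodic. For such mixed
systems Berry and Robnik \cite{BR} proposed that the spectrum is a superposition of a
Poisson sequence and an independent rigid sequence. If so, the fluctuations should have
the same exponents as in the integrable case. Our aim is to prove the corresponding
lower bounds for almost every metric that has an elliptic closed geodesic. Nothing is
assumed about the flow away from this geodesic.

The difficulty is the following. For a typical metric every closed geodesic is isolated
and contributes only $O(1)$ to $R_g$. Near an elliptic geodesic there are tori filled
with almost closed geodesics. At frequency $\lambda$ such a torus acts as an exact
family if its period is of order $\lambda^\eps$. But at such times no approximation to
the wave group is available in the rest of phase space, and the rest might cancel the
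contribution of the torus. Quasimodes do not settle the matter, since they describe
only part of the spectrum.

We include the metric in a family $g_s$ and give $s$ a small positive imaginary part.
For a suitable family this acts as a damping that vanishes only on the elliptic
geodesic. It suppresses the unknown part of the trace, and what is left can be computed
from the Birkhoff normal form. The two-constants theorem then transfers the lower bound
to almost all real $s$.

The ingredients have predecessors. Non-selfadjoint perturbations separate invariant
sets according to the averages of the perturbation \cite{Sj,HSV}. Subharmonicity in a
parameter gives lower bounds for Lyapunov exponents \cite{Her} and for numbers of
resonances \cite{Ch}. Statements about eigenfunctions for almost every value of a
parameter were obtained, by other methods, in \cite{Has,GH}. We use the normal form of
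Guillemin \cite{Gu} and Zelditch \cite{Ze}, and the genericity theorems of
\cite{KT,An,CM}.

For $n\ge3$ the function $R_g$ contains a non-oscillating term of order
$\lambda^{n-2}$, which comes from the scalar curvature \cite{JPT}. We therefore measure
the distance from $N_g$ to all polynomials.

We use the following conventions. The letters $C$, $c$ denote positive constants. They
may depend on the family of metrics and on parameters fixed earlier, but not on the
small parameter $h=1/\Lambda$. All estimates are meant for sufficiently small $h$. We
use the semiclassical calculus of \cite{Zw}, on half-densities. The unit cosphere
bundle is $S^*M=\{p=1\}$, where $p=|\xi|_g$, and $\{p,f\}$ is the derivative of $f$
along the geodesic flow.

\section{Statement of results}\label{s2}
A primitive closed geodesic $\gamma$ of length $L$ is called \emph{elliptic} if its
linear Poincar\'e map has $2d$ distinct eigenvalues $e^{\pm i\alpha_1},\dots,
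e^{\pm i\alpha_d}$ on the unit circle. Let $\mathcal E$ be the set of smooth metrics
that have an elliptic geodesic. It is open in the $C^2$ topology.

For example, let $f_1$ in \eqref{1.3} have a non-degenerate maximum at $x_1^0$. Then the
circle $x_1=x_1^0$ is a closed geodesic with
\[
 \alpha=\bigl(|f_1''(x_1^0)|/2\bigr)^{1/2}\oint\bigl(f_1(x_1^0)+f_2(x_2)\bigr)^{-1/2}dx_2 .
\]
If $\alpha\notin\pi\Z$, a whole neighbourhood of this Liouville metric lies in
$\mathcal E$.

An elliptic geodesic is called a \emph{twist} geodesic if two conditions hold.
\begin{enumerate}
\item[(a)] The numbers $\alpha_1,\dots,\alpha_d,\pi$ are linearly independent over
$\mathbb Q$.
\item[(b)] Write the rotation angles in the Birkhoff normal form of the Poincar\'e map
as $\alpha+L\beta\iota+O(|\iota|^2)$, where $\iota\in\R^d$ is the vector of actions.
Then the determinant of the symmetric matrix $\beta$ and its principal minors of order
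$d-1$ are non-zero.
\end{enumerate}

Let $\Gamma\subset S^*M$ be the union of the two orbits given by $\gamma$ with its two
orientations. Let $g_s$ be a smooth family of metrics, $g=g_{s_0}$, and
$\dot p=\partial_s|\xi|_{g_s}$ at $s=s_0$. We call a closed geodesic $\gamma$ of $g$
\emph{extremal} for the family if there are $f\in C^\infty(S^*M)$, $a_0\in\R$ and $c>0$
such that
\begin{equation}\label{2.1}
 \dot p+\{p,f\}\ge a_0+c\,\dist(\cdot,\Gamma)^2\ \text{ on }S^*M,
 \quad\text{with equality on }\Gamma .
\end{equation}

We next say what ``almost every metric'' means. Let $q_1,q_2,\dots$ be smooth symmetric
$2$-tensors whose span is dense in $C^\infty$. Let $\xi_k$ be independent real random
variables with densities. Suppose that, for some metric $g_*$, the series
\begin{equation}\label{2.2}
 g_*+\sum_k\xi_kq_k
\end{equation}
converges in $C^\infty$ almost surely. A set of metrics is \emph{null} if it has
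probability zero for every such series. If the densities are positive everywhere, as
for Gaussian series, every non-empty open set of metrics has positive probability.

The fluctuations are measured by
\begin{equation}\label{2.3}
 D_g(\Lambda)=\min_W\frac1\Lambda\int_\Lambda^{2\Lambda}|N_g-W|\,d\lambda,\qquad
 \Sigma_g^2(\Lambda,w)=\frac1\Lambda\int_\Lambda^{2\Lambda}
 |R_g(\lambda+w)-R_g(\lambda)|^2d\lambda ,
\end{equation}
where $W$ runs over polynomials of degree at most $n$. We say that $g$ has
\emph{property} (H) if
\begin{equation}\label{2.4}
 \limsup_{\Lambda\to\infty}\frac{\ln D_g(\Lambda)}{\ln\Lambda}\ge\frac{n-1}2
\end{equation}
and, when $n=2$, also
\begin{equation}\label{2.5}
 \limsup_{\Lambda\to\infty}\frac{\ln\Sigma^2_g(\Lambda,\Lambda^{-\kappa})}{\ln\Lambda}
 \ge1-\kappa\qquad\text{for every }\kappa\in(0,1).
\end{equation}

\begin{theor}
Let $M$ be a closed manifold of dimension $n\ge2$. Then assertions (1)--(3) hold.
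\begin{enumerate}
\item Almost every metric in $\mathcal E$ has property \textup{(H)}.
\item Let $g_s$ be any smooth one-parameter family of metrics. Let $\mathcal S$ be the
set of $s$ for which $g_s$ has an extremal twist geodesic. Then $g_s$ has property
\textup{(H)} for all $s\in\mathcal S$ outside a set of Lebesgue measure zero.
\item Let $n=2$. Property \textup{(H)} implies
\begin{equation}\label{2.6}
 R_g(\lambda)=\Omega_\pm(\lambda^{1/2-\eps})\qquad\text{for all }\eps>0 .
\end{equation}
There is a $C^2$-open and $C^2$-dense set of smooth metrics on $M$ in which almost every
metric has either an Anosov geodesic flow or property \textup{(H)}. On the sphere and on
the torus the first alternative does not occur.
\end{enumerate}
\end{theor}

The window in \eqref{2.5} contains on average about $\Lambda^{1-\kappa}$ eigenvalues. So
the right-hand side of \eqref{2.5} is the exponent of a Poisson sequence, whereas for a
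random matrix spectrum the variance is logarithmic. By assertion (3), within an open
dense set of surfaces the conjectured bound $R_g=O(\lambda^\eps)$ can hold typically
only in the Anosov case.

The theorem will be deduced from a lemma on the trace. Suppose that $g_0$ has a twist
geodesic $\gamma$ that is extremal for the family $g_s$. For small $s$ it continues to a
closed geodesic of $g_s$, whose length we write as $L\,\ell(s)$. Fix
$\chi\in C_0^\infty(1,2)$ with $\chi\ge0$, $\chi\not\equiv0$. Fix also a small
$\eps\in(0,\eps_0(n))$ and $\kappa\in[\eps,1-5\eps]$. Put
\begin{equation}\label{2.7}
 T=h^{-\kappa},\qquad r=h^{1-2\eps},\qquad\rho=h^{1-\eps},\qquad
 \sigma=C_1\,\rho\,T^{-1}\ln(1/h).
\end{equation}
Thus $\sigma\ll\rho\ll r$.

\begin{lot}
For a sufficiently large constant $C_1$ there is a continuous function $Z(t,s)$,
$T\le t\le2T$, entire in $s$, for which assertions (1)--(5) hold.
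\begin{enumerate}
\item If $|s|\le r$ and $\Im s\ge0$, then $|Z(t,s)|\le Ch^{-n}$.
\item If $s$ is real and $|s|\le r$, then
\begin{equation}\label{2.8}
 Z(t,s)=\int\chi(h\ell(s)\lambda)\,e^{it\ell(s)\lambda}\,dN_{g_s}(\lambda)+O(1).
\end{equation}
\item If $|\Re s|\le\rho$ and $\Im s=\sigma$, then $Z=2S+O(1)$, where $S$ is the
explicit exponential sum \eqref{4.6}.
\item If $\kappa=\eps$, then $|Z(t,i\sigma)|\ge h^{-1-d/2+n\eps}$ for some
$t\in[T,2T]$.
\item If $n=2$ and $\kappa\ge4\eps$, then
\[
 \int_T^{2T}|Z(t,u+i\sigma)|^2dt\ge T\,h^{-2+3\eps}
\]
for all $u$ in a subset of $[-\rho,\rho]$ of measure at least $\rho$.
\end{enumerate}
\end{lot}

\section{The results of Guillemin and Zelditch}\label{s3}
In this section we recall the normal form at $\gamma$ and extend it to the family $g_s$.

The model space is $(\R/L\Z)_x\times\R^d_y$, with dual variables $\tau,\eta$. Put
\[
 z=(y,\eta),\quad \iota_j=\tfrac12(y_j^2+\eta_j^2),\quad
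 I_j=\tfrac12(y_j^2+h^2D_{y_j}^2),\quad \omega=\alpha/L .
\]
For $\iota$ in the positive orthant we write $|\iota|=\sum\iota_j=|z|^2/2$, and likewise
$|I|=\sum I_j$. We expand Weyl symbols in powers of $z$, $h$ and $s$, with coefficients
smooth in $(x,\tau)$. The variable $z$ is given \emph{weight} $1$, and $h$ and $s$ are
given weight $2$.

The following is the theorem of Guillemin \cite{Gu}; see also \cite[Theorem B]{Ze}. We
have multiplied the operator by $h$ and rescaled $y$ by $\sqrt h$.

\smallskip
\emph{Suppose that $\gamma$ satisfies \textup{(a)}, and let $K\ge3$. Near the cone over
$\gamma$ in $T^*M$ there are symplectic coordinates $(x,\tau,z)$ in which this cone is
$\{z=0\}$ and dilations act by $(\tau,z)\mapsto(a\tau,\sqrt a\,z)$. They are quantized
by a Fourier integral operator $V$ from the model space to $M$, microlocally unitary
near $\{z=0,\ 1/8\le\tau\le8\}$. Near this set, modulo terms of weight at least $2K$,}
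\begin{equation}\label{3.1}
 V^*h\sqrt{-\Delta_{g_0}}\,V=F_0(hD_x,I,h),\qquad
 F_0=\tau+\omega\cdot\iota+hc_*+\sum_{j=1}^{K-2}\tau^{-j}\pi_j(\iota,h).
\end{equation}
\emph{Here $c_*\in\R$, and $\pi_j$ is a real homogeneous polynomial of degree $j+1$.}
\smallskip

Write $F_0=\fp(\tau,\iota)+hc_*+h\fa(\tau,\iota,h)$. The function
\begin{equation}\label{3.2}
 \fp=\tau+\omega\cdot\iota+\frac{\beta\iota\cdot\iota}{2\tau}+O(|\iota|^3)
\end{equation}
is the classical normal form, and it is homogeneous of degree $1$. The function
$\fa_0=\fa|_{h=0}$ is homogeneous of degree $0$ and vanishes at $\iota=0$.

Put $P_s=h\ell(s)\sqrt{-\Delta_{g_s}}$. On compact subsets of $\{p>0\}$ this is a smooth
family of semiclassical pseudodifferential operators. An operator is called \emph{real}
if it commutes with complex conjugation; $P_s$ is real.

\begin{lnf}
Suppose in addition that $\gamma$ is extremal. There is a finite product $U_s$ of real
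unitary operators $\exp(is^jB/h)$, with $j\ge1$ and $B$ a self-adjoint
pseudodifferential operator compactly microlocalized in $\{p>0\}$, such that
$Q_s=U_sP_sU_s^*$ has the following properties. First, modulo weight $2K$,
\begin{equation}\label{3.3}
 V^*Q_sV=F(hD_x,I,h,s),\qquad F=F_0+s\,\fb(\tau,\iota,h,s),
\end{equation}
where $F$ is a real polynomial in $(\iota,h,s)$ of degree less than $K$. Second, the
principal symbol $b$ of $\partial_sQ_s|_{s=0}$ satisfies
\begin{equation}\label{3.4}
 b\ge c\,\dist(\cdot,\R_+\Gamma)^2\qquad(1/4\le p\le4).
\end{equation}
Third, $\fb_0=\fb|_{h=s=0}$ is homogeneous of degree $1$, and
$c|\iota|\le\fb_0\le C|\iota|$ for small $\iota$ in the positive orthant.
\end{lnf}

\begin{proof}
Integrate \eqref{2.1} over $\gamma$ and use the first variation of length. This gives
$a_0=-\ell'(0)$. Since $\dot p$ is even in $\xi$, we may replace $f$ by its odd part.
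Extend $f$ homogeneously of degree $1$, and cut it off in $p$ outside a neighbourhood of
$[1/8,8]$.

Choose a self-adjoint $B$ with principal symbol $-f$ and with $iB$ real; this is
possible because $f$ is odd. After conjugation by $\exp(isB/h)$, the principal symbol of
the derivative at $s=0$ is
\[
 b_0=\dot p-a_0p+\{p,f\}.
\]
It satisfies \eqref{3.4} and vanishes on $\R_+\Gamma$. Hence
$b_0=b_2+O(|z|^3)$, where $b_2$ is a positive definite quadratic form in $z$.

Next we remove, in order of increasing weight, the terms that are not functions of
$(\tau,\iota,h,s)$. By \eqref{3.1} each of them contains a factor $s^j$ with $j\ge1$.
Let $\mathcal L$ be the Hamiltonian vector field of $\tau+\omega\cdot\iota$. On the
coefficient of $(y+i\eta)^\mu(y-i\eta)^{\mu'}$ it acts as
$\partial_x-i\omega\cdot(\mu-\mu')$. By (a), this operator is invertible on periodic
functions when $\mu\ne\mu'$. So for a real term $s^ja$ of a given weight we can solve
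\[
 \mathcal LG=a-\langle a\rangle,\qquad\langle G\rangle=0 .
\]
Here $\langle\cdot\rangle$ is the average over $x$ and over the rotations of the planes
$(y_i,\eta_i)$.

Conjugation by $\exp(is^jG^w/h)$ replaces $s^ja$ by $s^j\langle a\rangle$. All its other
contributions have higher weight. Indeed, $h^{-1}$ times the commutator of terms of
weights $w_1,w_2$ has weight at least $w_1+w_2-2$, and at least $w_1+w_2$ if one of them
does not depend on $z$. Apart from $\omega\cdot\iota$, no term of weight at most $2$
depends on $z$. Finally, the Weyl quantization of a polynomial in $\iota$ is a
polynomial in $I$ and $h$. After finitely many steps we obtain \eqref{3.3}.

To perform these steps on $M$, fix a smooth non-increasing function $\vartheta$, equal
to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Multiply each $G$ by
$\vartheta(|z|^2/r_0^2)$ and by a cutoff in $\tau$, and transfer the operator to $M$ by
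$V$. Then subtract its complex conjugate, which is microlocalized near the reversed
orbit. The resulting exponential is real.

Only the steps with $j=1$ and no factor $h$ change $b$. The corresponding $G$ are
homogeneous of degree $1$ and have degree at least $2$ in $z$. Since
$\mathcal L|z|^2=0$, we obtain
\[
 b=(1-\vartheta)\,b_2+\vartheta\,\langle b_2\rangle+O(|z|^3)\qquad(|z|\le r_0),
\]
uniformly in $r_0$. The same holds near the reversed orbit, and $b=b_0$ elsewhere. Both
quadratic forms are positive definite, so \eqref{3.4} holds for small $r_0$. The third
property follows because $\fb_0$ is a Taylor polynomial of $b$.
\end{proof}

\section{The trace at complex values of the parameter}\label{s4}
Choose $K$ with $K\eps\ge3n+3$, and put
\begin{equation}\label{4.1}
 \delta=c_0h^\eps ,
\end{equation}
where $c_0>0$ is small and depends only on $\beta$. Errors of size $\delta^K$ are
negligible below, even after multiplication by $h^{-2n-2}$.

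The operators $hD_x$, $I_j$ have an orthonormal basis of joint eigenfunctions $e_k$,
$k=(k_0,k')\in\Z\times\Z_{\ge0}^d$. The eigenvalues are
\[
 \tau_k=2\pi hk_0/L,\qquad \iota_k=h\bigl(k'+(\tfrac12,\dots,\tfrac12)\bigr).
\]
Let $\mathcal K$ be the set of $k$ with $1/4\le\tau_k\le4$ and $|\iota_k|\le\delta$. It
has $O(h^{-n})$ elements. Put $u_k=Ve_k$. The functions $u_k$, $\bar u_k$
$(k\in\mathcal K)$ are orthonormal modulo $O(h^\infty)$. Let $\Pi$ be the orthogonal
projection onto their span.

Write $Q^{(j)}$ for the Taylor coefficients of $Q_s$ at $s=0$, and put
\[
 \mu_k(s)=F(\tau_k,\iota_k,h,s)=\sum_{j<K}\mu_{k,j}s^j .
\]
For $k\in\mathcal K$ we have $e_k=\vartheta(|I|/2\delta)e_k$. This cutoff is a
pseudodifferential operator of class $S_{\eps/2}$, as one sees by rescaling $z$ by
$\sqrt\delta$. On its support a term of weight $2m$ is $O(\delta^m)$ in the same class.
Therefore \eqref{3.3} gives
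\begin{equation}\label{4.2}
 Q^{(j)}u_k=\mu_{k,j}u_k+O(\delta^{K-j})\qquad(0\le j<K).
\end{equation}

Choose $\psi\in C_0^\infty(1/2,3)$ with $0\le\psi\le1$ and $\psi=1$ on $[1,2]$. Put
$\Psi=\psi(P_0)$. For complex $s$ define
\begin{equation}\label{4.3}
 H(s)=P_0+\sum_{j=1}^{K-1}s^j\,\Psi Q^{(j)}\Psi+s(1-\Psi^2).
\end{equation}
This is a bounded perturbation of $P_0$, and $H(s)^*=H(\bar s)$.

For real $s$ the operators $\chi(Q_s)$ form a smooth family of compactly microlocalized
pseudodifferential operators. Their derivatives in $s$ have trace norm $O(h^{-n})$. Let
$X(s)$ be the Taylor polynomial of $\chi(Q_s)$ of degree $K-1$. The function in the
lemma on the trace is
\begin{equation}\label{4.4}
 Z(t,s)=\Tr\bigl(X(s)\,e^{itH(s)/h}\bigr).
\end{equation}
It is entire in $s$.

Let $\chi_k(s)$ be the Taylor polynomial of $\chi(\mu_k(s))$ of degree $K-1$. For complex
$s$ with $|s|\le\delta$ we have
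\begin{equation}\label{4.5}
 H(s)u_k=\tilde\mu_k(s)u_k+O(\delta^K),\qquad X(s)u_k=\chi_k(s)u_k+O(\delta^K),
\end{equation}
where the polynomial $\tilde\mu_k$ equals $\mu_k$ whenever $\chi_k\not\equiv0$. The first
relation follows from \eqref{4.2} and from $\Psi u_k=\psi(\mu_k(0))u_k+O(\delta^K)$. The
second holds for real $s$ by \eqref{4.2} and the spectral theorem. It extends to the disc
because its error term is a polynomial in $s$ of degree less than $K$. The coefficients
of $H$ and $X$ are real operators, so \eqref{4.5} also holds for $\bar u_k$, with the
same eigenvalues.

The sum in assertion (3) of the lemma is
\begin{equation}\label{4.6}
 S(t,s)=\sum_{k\in\mathcal K}\vartheta(|\iota_k|/\delta)\,\chi_k(s)\,e^{it\mu_k(s)/h}.
\end{equation}
Let $s=u+i\sigma$ with $|u|\le\rho$. Both $th$ and $t\rho^2/h$ are $O(h^{3\eps})$. So, apart
from the constant factor $e^{itc_*}$, the summand in \eqref{4.6} is the value at
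$(\tau_k,\iota_k)$ of
\begin{equation}\label{4.7}
 A\,\exp\Bigl(\frac{it\fp}h+it\fa_0+\frac{itu\fb_0}h\Bigr),\qquad
 A=\vartheta\Bigl(\frac{|\iota|}\delta\Bigr)\,e^{-\sigma t\fb_0/h}\,
 \bigl(\chi(\tau)+h^\eps\chi_*(\tau,\iota)\bigr).
\end{equation}
Here $\chi_*$ is supported in $1<\tau<2$ and is bounded with all its derivatives.

By \eqref{2.7} and the lemma on the normal form, $\sigma t\fb_0/h$ is comparable to
$C_1\ln(1/h)\,|\iota|/\delta$ in the positive orthant. Thus each derivative
$\partial_\tau$ or $\delta\partial_\iota$ of $A$ costs a factor $O(\ln(1/h))$. Once
$C_1$ is fixed, there is $\nu_0\in(0,1/2)$ such that
\begin{equation}\label{4.8}
 h^{\eps/2}\le e^{-\sigma t\fb_0/h}\le1\qquad\text{for }|\iota|\le\nu_0\delta .
\end{equation}

\section{Proof of the lemma on the trace}\label{s5}
We prove the five assertions in turn.

\subsection{Proof of assertion (1)}
The coefficient of $s$ in \eqref{4.3} is $H_1=\Psi Q^{(1)}\Psi+1-\Psi^2$. Its principal
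symbol $\psi(p)^2b+1-\psi(p)^2$ is non-negative by \eqref{3.4}. The sharp G\aa rding
inequality gives $H_1\ge-Ch$. Since $|\Im s^j|\le j|s|^{j-1}|\Im s|$,
\begin{equation}\label{5.1}
 \Im H(s)=(\Im s)\bigl(H_1+O(|s|)\bigr).
\end{equation}
So $\Im H(s)\ge-Cr^2$ in the half-disc $|s|\le r$, $\Im s\ge0$.

If $v(t)=e^{itH/h}v(0)$, then $\frac d{dt}\|v\|^2=-\frac2h\langle(\Im H)v,v\rangle$. As
$Tr^2/h\le h^\eps$, we obtain in the half-disc
\begin{equation}\label{5.2}
 \|e^{itH(s)/h}\|\le2\qquad(0\le t\le2T).
\end{equation}
The trace norm of $X(s)$ is $O(h^{-n})$, and assertion (1) follows.

\subsection{Proof of assertion (2)}
Let $s$ be real and $|s|\le r$. The operator $\chi(Q_s)$ commutes with $Q_s$ and is
microlocalized in $\{1<p<2\}$, where $\psi=1$. Therefore
\[
 H(s)\chi(Q_s)-\chi(Q_s)Q_s=(H(s)-Q_s)\chi(Q_s)=O(\delta^K).
\]
This operator has rank $O(h^{-n})$. Both $H(s)$ and $Q_s$ are self-adjoint, so
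Duhamel's formula gives
\[
 e^{itH(s)/h}\chi(Q_s)=\chi(Q_s)e^{itQ_s/h}+O(h^{-n-2}\delta^K)
\]
in trace norm. Also $X(s)-\chi(Q_s)=O(h^{-n}\delta^K)$ in trace norm. Since $Q_s$ is
unitarily equivalent to $P_s$, we obtain \eqref{2.8}.

\subsection{Proof of assertion (3)}
We first show that the damping is strong on the kernel of $\Pi$. Choose a non-negative
$\psi_1\in C_0^\infty(1/4,4)$ equal to $1$ on $[1/3,7/2]$. Let $\Theta$ be the sum of
$V\psi_1(hD_x)\vartheta(|I|/\delta)V^*$ and its complex conjugate.

On the one hand, $\Theta$ is a linear combination of the operators
$\langle\cdot,u_k\rangle u_k$ and $\langle\cdot,\bar u_k\rangle\bar u_k$ with
$k\in\mathcal K$. So it vanishes on $\ker\Pi$. On the other hand, $\Theta$ is a
pseudodifferential operator of class $S_{\eps/2}$. Its principal symbol is non-negative,
and it equals $1$ where $1/2\le p\le3$ and $|\iota|\le\delta/2$, near either orbit.

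By \eqref{3.4}, the principal symbol of $H_1+\delta\Theta$ is at least $c\delta$
everywhere. The error in G\aa rding's inequality is $O(h^{1-\eps})=o(\delta)$. Hence
\begin{equation}\label{5.3}
 \langle H_1v,v\rangle\ge c\delta\|v\|^2\qquad(v\in\ker\Pi).
\end{equation}

Put $H'=\Pi H\Pi+(1-\Pi)H(1-\Pi)$. Applying \eqref{4.5} at $s$ and at $\bar s$, we find
$\|H-H'\|=O(h^{-n}\delta^K)$. The bound \eqref{5.2} also holds for $H'$. By Duhamel's
formula the two groups differ by $O(h^{-n-2}\delta^K)$.

Now let $\Im s=\sigma$ and $|\Re s|\le\rho$. By \eqref{5.1} and \eqref{5.3},
$\Im H'\ge c\sigma\delta$ on $\ker\Pi$. Therefore
\[
 \|e^{itH'/h}(1-\Pi)\|\le e^{-c\sigma\delta T/h}=h^{cc_0C_1}\le h^n
\]
if $C_1$ is large. It follows that $Z=\Tr(Xe^{itH/h}\Pi)+O(1)$.

By \eqref{4.5} and \eqref{5.1} we have $\Im\tilde\mu_k\ge-Cr^2$. One more application of
\eqref{4.5} and Duhamel's formula gives
\[
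 Z(t,s)=2\sum_{k\in\mathcal K}\chi_k(s)e^{it\mu_k(s)/h}+O(1).
\]
The terms with $|\iota_k|\ge\delta/2$ are $O(h^{cC_1})$, because $\fb_0\ge c|\iota|$. For
large $C_1$ we may therefore insert the factor $\vartheta(|\iota_k|/\delta)$. This proves
assertion (3). The constant $C_1$ is now fixed.

\subsection{Proof of assertion (4)}
Here $T=h^{-\eps}$ and $u=0$. We choose $t$ so that exactly one resonant torus contributes
to $S$.

Let $\nu>0$ be a small constant. By (a), the points $m\alpha$ are equidistributed modulo
$2\pi\Z^d$. So there are $m\in\Z$ and $l\in\Z^d$ such that $Lm\in[5T/4,7T/4]$ and all
coordinates of
\[
 v_0=\beta^{-1}(2\pi l-m\alpha)
\]
lie in $[\nu,2\nu]$. Consider the equations
\begin{equation}\label{5.4}
 t\,\nabla_\iota\fp(1,\iota^*)=2\pi l,\qquad t\,\partial_\tau\fp(1,\iota^*)=Lm .
\end{equation}
By \eqref{3.2}, their quotient reads $\beta\iota^*+O(|\iota^*|^2)=\beta v_0/(Lm)$. Hence
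they have a solution with $t=Lm+O(1/m)$ and $v^*:=t\iota^*=v_0+O(1/m)$.

Fix $\tau=\tau_k\in(1,2)$, and let $S_\tau$ be the sum of \eqref{4.7} over $k'$. We extend
the amplitude $Ae^{it\fa_0}$ beyond the positive orthant by the same formula, reading
$|\iota|$ as $\sum\iota_j$, and multiply it by $\prod_j\vartheta(-t^2\iota_j)$. This does
not change $S_\tau$. We obtain a compactly supported amplitude $a(\iota)$ with
$\partial^\mu a=O(t^{2|\mu|})$.

In the variable $v=t\iota$, which is $O(c_0)$ on the support of $a$, we have
\begin{equation}\label{5.5}
 t\,\nabla_\iota\fp(\tau,\iota)-2\pi l=\tau^{-1}\beta(v-\tau v^*)+O(1/t).
\end{equation}
For small $c_0$ and $\nu$, all components of this vector are less than $1$ in modulus. So
the gradient of the phase with respect to $k'$ lies in $2\pi\Z^d$ only at $v=\tau v^*$.

Using a fixed partition of unity in $v-\tau v^*$, write $a=a_0+a_1+\dots+a_d$. Here $a_0$
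is supported in the open positive orthant and equals $a$ near $v=\tau v^*$. For $j\ge1$,
the $j$th component of \eqref{5.5} is bounded away from zero on the support of $a_j$.

\emph{The terms $a_j$, $j\ge1$.} Write $E(k_j)=e^{it\fp/h}$ as a function of $k_j$, and
put $J=E(k_j+1)/E(k_j)-1$. Then $|J|\ge c$ on the support of $a_j$. With
$\tilde a=a_j/J$, summation by parts gives
\[
 \sum_{k_j\ge0}a_jE=-\tilde a(-1)E(0)
 -\sum_{k_j\ge0}\bigl(\tilde a(k_j)-\tilde a(k_j-1)\bigr)E(k_j).
\]
The new amplitude is smaller by a factor $ht^2$. Repeating this step, we are left with a
negligible error and a bounded number of sums over the face $k_j=0$. For $d=1$ these are
$O(1)$.

For $d>1$, the Hessian of $\fp$ along the face is non-degenerate by (b). Multiply a face
sum by any linear phase and extend it to all of $\Z^{d-1}$. Poisson's formula and
stationary phase bound the result by $h^{-(d-1)/2}t^{C(n)}$, since only boundedly many
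frequencies can be stationary. The indicator function of a box in $\Z^{d-1}$ with sides at
most $1/h$ has a Fourier transform of $L^1$ norm $O(\ln^{d-1}(1/h))$. So the sums over the
face itself are also $O(h^{-(d-1)/2}t^{C(n)})$.

\emph{The term $a_0$.} This sum extends over all of $\Z^d$, and we apply Poisson's
formula. Only the frequency $l$ is stationary, and its critical point is
$\iota=\tau\iota^*$. By Euler's identity and \eqref{5.4}, the critical value of
$(t\fp-2\pi l\cdot\iota)/h$ is
\[
 \frac\tau h\bigl(t\fp(1,\iota^*)-2\pi l\cdot\iota^*\bigr)=\frac{\tau Lm}h=2\pi k_0m .
\]
Stationary phase now gives
\[
 S_\tau=e_*\,(\tau/ht)^{d/2}\,a(\tau\iota^*)+O\bigl(h^{-(d-1)/2}t^{C(n)}\bigr),
\]
where $|e_*|\asymp1$ and $e_*$ does not depend on $\tau$.

The factor $e^{it\fa_0(\tau,\tau\iota^*)}$ in $a$ does not depend on $\tau$ either. For
small $\nu$ the bound \eqref{4.8} applies at $\tau\iota^*$. Hence
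\[
 \Re A(\tau,\tau\iota^*)\ge h^{\eps/2}\chi(\tau)-Ch^\eps .
\]
Summing over $k_0$, we obtain
\[
 |S(t,i\sigma)|\ge c\,h^{-1+\eps/2}(ht)^{-d/2}-Ch^{-1-(d-1)/2}t^{C(n)} .
\]
For $\eps<\eps_0(n)$ the first term dominates. Together with assertion (3), this proves
assertion (4).

\subsection{Proof of assertion (5)}
Now $d=1$, and many resonant tori contribute. We show that for most $u$ most of their
contributions are concentrated at different times. Note that
\begin{equation}\label{5.6}
 1/T\le h^{4\eps},\qquad T\rho\le h^{4\eps}.
\end{equation}
Split $S=S'+S''$ by inserting in \eqref{4.7} the factors $\vartheta(T\iota/\tau)$ and
$1-\vartheta(T\iota/\tau)$.

In $S'$ we have $\iota=O(1/T)$. The derivative of the phase with respect to $k_0$ is then
$(2\pi/L)(t+O(1/T))$. Poisson's formula in $k_0$ gives
\begin{equation}\label{5.7}
 S'=O(h^\infty)\qquad\text{if }\dist(t,L\Z)\ge\delta^2 .
\end{equation}

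In $S''$ we apply Poisson's formula in $k'$, with phase $t\fp/h$, and regard the other
factors as the amplitude. Each derivative of the amplitude in $\iota$ costs
$O(Th^{-\eps})$. The stationary phase expansion \cite[Theorem 7.7.5]{HoI} therefore
proceeds in powers of $(Th^{-\eps})^2h/T\le h^{3\eps}$.

For the frequency $l$ the critical point is $\iota=\tau\iota_l$, where
$\iota_l=\iota_l(t)$ solves $t\,\partial_\iota\fp(1,\iota_l)=2\pi l$. Write
$\fp^l=\fp(1,\iota_l)$ and $\fb^l=\fb_0(1,\iota_l)$. By the homogeneity of $\fp$, $\fa_0$
and $\fb_0$,
\begin{equation}\label{5.8}
 \begin{gathered}
 S''=(ht)^{-1/2}\sum_{l:\ 0<\iota_l\le\delta}e_l\sum_{k_0}a_l(\tau_k)\,
 e^{2\pi ik_0\varphi_l/L}+O(h^\infty),\\
 \varphi_l(t,u)=t\fp^l-2\pi l\iota_l+ut\fb^l .
 \end{gathered}
\end{equation}
Here $|e_l|\asymp1$, and $e_l$ does not depend on $\tau$. The function $a_l$ is supported
in $(1,2)$, and each of its derivatives is bounded by a power of $\ln(1/h)$. If
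$\iota_l\ge1/T$, then $a_l=\tau^{1/2}A(\tau,\tau\iota_l)+O(h^{3\eps})$.

Two facts about the inner sum in \eqref{5.8} follow. It is $O(h^\infty)$ if
$\dist(\varphi_l,L\Z)\ge h^{1-\eps/2}$. By \eqref{4.8}, its real part is at least
$ch^{-1+\eps/2}$ if
\begin{equation}\label{5.9}
 \nu_0\delta/4\le\iota_l\le\nu_0\delta/2\qquad\text{and}\qquad
 \dist(\varphi_l,L\Z)\le h/10 .
\end{equation}

Since $\omega\ne0$ and $\beta\ne0$, the first condition in \eqref{5.9} defines an interval
$J_l$ of values of $t$, of length $\asymp\delta T$. We have $J_l\subset[T,2T]$ for
$\asymp T$ values of $l$. Moreover
\begin{equation}\label{5.10}
 \partial_t\varphi_l=\fp^l+O(\rho)=1+\omega\iota_l+O(\delta^2).
\end{equation}
Let $\mathcal P$ be the set of pairs $(l,m)$ such that $J_l\subset[T,2T]$ and the equation
$\varphi_l(t,0)=Lm$ has a root in the middle third of $J_l$. Then
$\#\mathcal P\asymp\delta T^2$. For $|u|\le\rho$ this root continues to a root
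$t_{lm}(u)$ of $\varphi_l(t,u)=Lm$, and it moves by $o(1)$.

Call a pair \emph{good} for $u$ if, at $t=t_{lm}(u)$, both of the following hold:
\begin{enumerate}
\item[(i)] $\dist(t,L\Z)\ge2\delta^2$;
\item[(ii)] $\dist(\varphi_{l'},L\Z)\ge2h^{1-\eps/2}$ whenever $0<|l'-l|\le C\delta T$.
\end{enumerate}
The constant $C$ is chosen so that (ii) covers all the other terms of \eqref{5.8}.

By \eqref{5.10}, as $m$ increases the roots $t_{lm}$ move modulo $L$ in steps of constant
sign and of size $\asymp\delta$. So for each $l$ condition (i) fails for
$O(1+\delta^2T)$ values of $m$. This is a proportion $o(1)$ of all pairs.

For (ii), we compute from \eqref{5.8} and \eqref{5.10} that
\[
 \frac d{du}\,\varphi_{l'}(t_{lm}(u),u)
 =t\,\fp^{l'}\Bigl(\frac{\fb^{l'}}{\fp^{l'}}-\frac{\fb^{l}}{\fp^{l}}\Bigr)+O(T\rho).
\]
The function $(\fb_0/\fp)(1,\iota)$ has positive derivative at $\iota=0$, and
$|\iota_{l'}-\iota_l|\asymp|l'-l|/T$. By \eqref{5.6}, the right-hand side therefore has
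constant sign and modulus $\asymp|l'-l|$. The total variation of $\varphi_{l'}$ over
$|u|\le\rho$ is $o(1)$. Consequently, for a given pair, (ii) fails on a set of $u$ of measure
at most
\[
 C\sum_{0<|l'-l|\le C\delta T}\frac{h^{1-\eps/2}}{|l'-l|}=o(\rho).
\]
By Chebyshev's inequality, for all $u$ in a subset of $[-\rho,\rho]$ of measure at least
$\rho$, at least half of the pairs are good.

Fix such a $u$. For a good pair, consider the interval $|t-t_{lm}(u)|\le h/20$. On it $S'$
and all terms of \eqref{5.8} except the $l$th are negligible. So there
\[
 |Z(t,u+i\sigma)|\ge c\,(hT)^{-1/2}h^{-1+\eps/2}.
\]
By (ii), the intervals of different good pairs are disjoint. Hence
\[
 \int_T^{2T}|Z|^2dt\ge c\,\delta T^2\cdot h\cdot T^{-1}h^{-3+\eps}\ge c\,T\,h^{-2+2\eps}.
\]
This proves assertion (5), and with it the lemma on the trace.

\section{Proof of the theorem}\label{s6}
We first prove assertion (2), then deduce assertions (1) and (3).

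\subsection{One-parameter families}\label{s61}
For $\eps>0$ and $j\in\mathbb N$, let $\mathcal A(\eps,j)$ be the set of metrics with
\[
 D_g(\Lambda)\le\Lambda^{d/2-(n+2)\eps}\qquad\text{for all }\Lambda\ge j .
\]
If $n=2$ and $4\eps\le\kappa\le1-5\eps$, let $\mathcal B(\eps,\kappa,j)$ be the set of
metrics for which some $\kappa'\in[\kappa+\eps,\kappa+2\eps]$ satisfies
\[
 \Sigma_g^2(\Lambda,\Lambda^{-\kappa'})\le\Lambda^{1-\kappa'-6\eps}
 \qquad\text{for all }\Lambda\ge j .
\]
These sets are closed, because the eigenvalues depend continuously on $g$. A metric fails
(H) exactly when it lies in one of them with rational $\eps<\eps_0(n)$ and rational
$\kappa$. In particular, (H) defines a Borel set.

Fix one of these countably many sets, and let $E$ be the set of $s$ for which $g_s$ belongs
to it. By Lebesgue's density theorem, it suffices to show that no density point of $E$ lies
in $\mathcal S$. Suppose that one does, and shift it to $s=0$. We apply the lemma on the
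trace with $h=1/\Lambda$.

Let $\varpi(s)$ be the harmonic measure of $\partial\mathbb D\setminus E$ in the half-disc
$\mathbb D=\{|s|<r,\ \Im s>0\}$. Let $\mathsf P_\sigma$ be the Poisson kernel of the upper
half-plane. For $|u|\le\rho$,
\begin{equation}\label{6.1}
 \varpi(u+i\sigma)\le(\mathsf P_\sigma*1_{\R\setminus E})(u)+C\sigma/r .
\end{equation}
Since $0$ is a density point of $E$, we have $\varpi(i\sigma)\to0$ as $h\to0$.

\emph{The set $\mathcal A$.} Take $\kappa=\eps$, and take $t$ from assertion (4) of the
lemma. Let $W$ attain the minimum in \eqref{2.3} for $g_s$. Its mean modulus on
$[\Lambda,2\Lambda]$ is $O(\Lambda^n)$, so replacing $dN_{g_s}$ by $dW$ in \eqref{2.8} gives
an integral that is $O(h^\infty)$. Integrating the difference by parts, we obtain for
$s\in E\cap[-r,r]$
\[
 |Z(t,s)|\le C\,t\Lambda\,D_{g_s}(\Lambda)+C\le C\Lambda^{1+d/2-(n+1)\eps}.
\]
On the rest of $\partial\mathbb D$ we have $|Z|\le C\Lambda^n$. The function $\ln|Z(t,\cdot)|$
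is subharmonic, so
\[
 \ln|Z(t,i\sigma)|\le\bigl(1+d/2-(n+1)\eps+n\,\varpi(i\sigma)\bigr)\ln\Lambda+C .
\]
For large $\Lambda$ this contradicts assertion (4).

\emph{The set $\mathcal B$.} Let $s\in E\cap[-r,r]$. Put $w=\Lambda^{-\kappa'}$,
$\ell=\ell(s)$ and $Y(\lambda)=\chi(h\ell\lambda)R_{g_s}(\lambda)$. The main term of
\eqref{1.2} contributes $O(h^\infty)$ to \eqref{2.8}. Hence
\[
 Z(t,s)=-it\ell\int Ye^{it\ell\lambda}d\lambda
 -h\ell\int\chi'(h\ell\lambda)R_{g_s}(\lambda)e^{it\ell\lambda}d\lambda+O(1).
\]
The bound $R_{g_s}=O(\Lambda)$ is uniform in $s$. So the second term has squared
$L^2(dt)$ norm $O(\Lambda)$, and
\[
 \|Y(\cdot+w)-Y\|_{L^2}^2\le C\Lambda\,\Sigma^2_{g_s}(\Lambda,w)+C\Lambda w^2 .
\]
For $T\le t\le2T$ we have $tw\le2\Lambda^{-\eps}$, and therefore
$|e^{it\ell w}-1|\ge ctw$. Plancherel's formula now gives
\[
 \mathcal I(s):=\int_T^{2T}|Z(t,s)|^2dt\le Cw^{-2}\Lambda\,\Sigma_{g_s}^2(\Lambda,w)+C\Lambda
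 \le C\,T\Lambda^{2-4\eps}.
\]

The function $\ln\mathcal I$ is subharmonic, and $\mathcal I\le CT\Lambda^4$ in $\mathbb D$.
Let $\mathcal U$ be the set of $u$ from assertion (5). Since
$\rho^{-1}1_{[-\rho,\rho]}\le2\pi\mathsf P_\rho$, the mean of \eqref{6.1} over $\mathcal U$ is
at most
\[
 2\pi(\mathsf P_{\rho+\sigma}*1_{\R\setminus E})(0)+C\sigma/r=o(1).
\]
So for some $u\in\mathcal U$ we have $\mathcal I(u+i\sigma)\le T\Lambda^{2-4\eps+o(1)}$. This
contradicts assertion (5). Assertion (2) of the theorem is proved.

\subsection{Almost all metrics}\label{s62}
Fix a series \eqref{2.2}. Let $\mathcal Q$ be the countable dense set of finite rational
combinations of the $q_k$. Suppose that a Borel set meets every line parallel to some
$q\in\mathcal Q$ in a set of Lebesgue measure zero. Then it has probability zero. To see
this, condition on the $\xi_k$ that are not involved in $q$ and apply Fubini's theorem.

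Let $g\in\mathcal E$ have an elliptic geodesic $\gamma$. For $g'$ in a convex
$C^\infty$-neighbourhood $\mathcal N$ of $g$, it continues smoothly to an elliptic geodesic
$\gamma(g')$. Countably many such neighbourhoods, however small, cover $\mathcal E$. So it
suffices to prove the following two statements for small $\mathcal N$.
\begin{enumerate}
\item[(A)] There is $q\in\mathcal Q$ such that, for every $g'\in\mathcal N$, the geodesic
$\gamma(g')$ is extremal for the family $g'+sq$.
\item[(B)] For almost every $g'\in\mathcal N$, the geodesic $\gamma(g')$ is a twist geodesic.
\end{enumerate}
Indeed, consider the Borel set of $g'\in\mathcal N$ for which $\gamma(g')$ is a twist geodesic
and (H) fails. By (A) and \ref{s61}, it meets each line parallel to $q$ in a set of measure
zero.

\emph{Proof of \textup{(A)}.} The curve $\gamma$ has finitely many self-intersections. Choose
a smooth $\phi\ge0$ on $M$ that vanishes exactly on $\gamma$ and, near one simple point of
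$\gamma$, equals the squared distance to $\gamma$. For $q_0=-2\phi g$ we have $\dot p=\phi$ on
$S^*M$. Let $G^t$ be the geodesic flow, and put
\[
 f_0=\int_0^{2L}\Bigl(1-\frac t{2L}\Bigr)\phi\circ G^t\,dt,\qquad
 b_*=\phi+\{p,f_0\}=\frac1{2L}\int_0^{2L}\phi\circ G^t\,dt .
\]
The function $b_*$ vanishes exactly on $\Gamma$. Its transversal Hessian there is the mean of
$\operatorname{Hess}\phi(Y,Y)$ along $\gamma$, where $Y$ is a normal Jacobi field. This is
positive definite, because a non-zero Jacobi field has isolated zeros. Thus \eqref{2.1} holds
for $(g,q_0)$.

Now let $(g',q)$ be close to $(g,q_0)$, and identify the cosphere bundles radially. Then
$b'=\dot p'+\{p',f_0\}$ is $C^\infty$-close to $b_*$. Let $a_0$ be the mean of $\dot p'$ over
$\gamma(g')$; it is the same for both orientations.

We seek $f_1$ such that $b'-a_0+\{p',f_1\}$ vanishes to second order on
$\Gamma'=\Gamma(g')$. The restriction of $f_1$ to $\Gamma'$ is found by integration. Its
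transversal differential must be a periodic solution of the adjoint variational equation with
a small right-hand side. Such a solution exists and is small, since $1$ is not an eigenvalue
of the Poincar\'e map. Extend $f_1$ to $S^*M$ with a fixed cutoff.

Then $b'-a_0+\{p',f_1\}$ is $C^\infty$-close to $b_*$ and vanishes to second order on
$\Gamma'$. So it is at least $c\dist(\cdot,\Gamma')^2$. Taking $q\in\mathcal Q$ close to
$q_0$ proves (A).

\emph{Proof of \textup{(B)}.} Let $\Phi(g')$ be one of the functions $k\cdot\alpha-2\pi l$,
with $k\in\Z^d\setminus0$ and $l\in\Z$, or one of the minors in (b). The minors are considered
on the open set where there are no resonances of order at most $4$. There are countably many
such functions, each is smooth, and we must show that each has a null zero set.

We use the theorem of Klingenberg and Takens \cite{KT}. Suppose we are given a closed geodesic
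and an open, dense, conjugation-invariant set of $k$-jets of symplectic maps. Then an
arbitrarily small perturbation of the metric, vanishing to second order along the geodesic,
puts the $k$-jet of its Poincar\'e map into that set.

Let $\Phi(g')=0$. By this theorem, with $k=3$, there is a small such perturbation $q$ with
$\Phi(g'+q)\ne0$. The curve $\gamma(g')$ is a geodesic of $g'+sq$ for $0\le s\le1$. The jets of
its Poincar\'e map solve linear differential equations whose coefficients are analytic in $s$.
Hence $\Phi(g'+sq)$ is analytic on $[0,1]$, and its zero at $s=0$ has finite order.

The property of having a zero of finite order persists under small changes of $q$, so it holds
for some $q\in\mathcal Q$. For each fixed $q$, the zeros of finite order on a line parallel to
$q$ are isolated. So the zero set of $\Phi$ is a countable union of Borel sets of probability
zero. This proves (B), and with it assertion (1) of the theorem.

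\subsection{Surfaces}
Let $n=2$. The asymptotics of the heat trace give
\[
 \int_0^\infty R_g(\lambda)\,\frac{2\lambda}{\Lambda^2}\,e^{-\lambda^2/\Lambda^2}d\lambda=O(1).
\]
Suppose that $R_g$ or $-R_g$ is bounded above by $C(1+\lambda)^\theta$, with $0\le\theta<1/2$.
Then the same integral of $|R_g|$ is $O(\Lambda^\theta)$. So $D_g(\Lambda)=O(\Lambda^\theta)$,
contrary to \eqref{2.4}. This proves \eqref{2.6}.

Contreras and Mazzucchelli \cite{CM} proved the following. On any closed surface there is a
$C^2$-open and dense set of smooth metrics, each of which has an Anosov geodesic flow or a
closed geodesic with multipliers on the unit circle. By the bumpy metric theorem \cite{An}, the
metrics for which no multiplier is a root of unity are dense. Hence the union of $\mathcal E$
and the set of Anosov metrics is $C^2$-dense. It is also $C^2$-open. The sphere and the torus
carry no Anosov metrics. Assertion (3) now follows from assertion (1), and the theorem is
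proved.

\medskip
We end with two remarks. First, for $n=2$ assertion (1) also holds within each conformal
class, with the $q_k$ taken to be multiples of $g_*$. The tensor $q_0$ in \ref{s62} is already
conformal. In (B) one uses the conformal factors $1+sa(x)y^2$ and $1+sa(x)y^4$ in Fermi
coordinates near a simple arc of $\gamma$, with $a\ge0$, $a\not\equiv0$. They change $\alpha$
and $\beta$ at non-zero rates, proportional to $\int a|Y|^2dx$ and $\int a|Y|^4dx$
respectively, where $Y$ is the complex Floquet solution of the Jacobi equation.

Second, the theorem has definite limits. It concerns almost every metric, and we do not know
whether the exceptional set in $\mathcal E$ is empty. It gives an upper limit in $\Lambda$, not
a bound for all large $\Lambda$. The open dense set in assertion (3) is not claimed to have full
probability. Finally, we prove no upper bounds, although the picture of Berry and Robnik
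suggests that the exponents in \eqref{2.4} and \eqref{2.5} cannot be increased for almost all
metrics.

\begin{thebibliography}{99}
\bibitem{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math.
121 (1968).
\bibitem{DG} J. J. Duistermaat, V. Guillemin, \emph{The spectrum of positive elliptic operators
and periodic bicharacteristics}, Invent. Math. 29 (1975).
\bibitem{CG} Y. Canzani, J. Galkowski, \emph{Logarithmic improvements in the Weyl law and
exponential bounds on the number of closed geodesics are predominant}, arXiv:2204.11921.
\bibitem{Ha} G. H. Hardy, \emph{On the expression of a number as the sum of two squares}, Quart.
J. Math. 46 (1915).
\bibitem{P1} D. A. Popov, \emph{Asymptotic behaviour of the positive spectrum of a family of
periodic Sturm--Liouville problems under continuous passage from a definite problem to an
indefinite one} (in Russian), arXiv preprint, December 2006.
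\bibitem{KMS} D. V. Kosygin, A. A. Minasov, Ya. G. Sinai, \emph{Statistical properties of the
spectra of Laplace--Beltrami operators on Liouville surfaces}, Russian Math. Surveys 48:4 (1993).
\bibitem{BKS} P. M. Bleher, D. V. Kosygin, Ya. G. Sinai, \emph{Distribution of energy levels of
quantum free particle on the Liouville surface and trace formulae}, Comm. Math. Phys. 170 (1995).
\bibitem{P2} D. A. Popov, \emph{On the second term in the Weyl formula for the spectrum of the
Laplace operator on the two-dimensional torus and the number of integer points in spectral
domains}, Izv. Math. 75:5 (2011), 1007--1045.
\bibitem{P3} D. A. Popov, \emph{Spectrum of the Laplace operator on closed surfaces}, Russian
Math. Surveys 77:1 (2022), 81--97.
\bibitem{Sa} P. Sarnak, \emph{Arithmetic quantum chaos}, Israel Math. Conf. Proc. 8 (1995).
\bibitem{EPT} S. Eswarathasan, I. Polterovich, J. A. Toth, \emph{Smooth billiards with a large
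Weyl remainder}, arXiv:1304.6440.
\bibitem{He} D. Hejhal, \emph{The Selberg trace formula for $PSL(2,\R)$}, vol. I, Lecture Notes
in Math. 548, Springer, 1976.
\bibitem{JPT} D. Jakobson, I. Polterovich, J. A. Toth, \emph{A lower bound for the remainder in
Weyl's law on negatively curved surfaces}, arXiv:math/0612250.
\bibitem{BR} M. V. Berry, M. Robnik, \emph{Semiclassical level spacings when regular and chaotic
orbits coexist}, J. Phys. A 17 (1984).
\bibitem{Sj} J. Sj\"ostrand, \emph{Asymptotic distribution of eigenfrequencies for damped wave
equations}, Publ. RIMS 36 (2000).
\bibitem{HSV} M. Hitrik, J. Sj\"ostrand, S. V\~u Ng\d{o}c, \emph{Diophantine tori and spectral
asymptotics for nonselfadjoint operators}, Amer. J. Math. 129 (2007).
\bibitem{Her} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov\dots},
Comment. Math. Helv. 58 (1983).
\bibitem{Ch} T. Christiansen, \emph{Several complex variables and the distribution of resonances
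in potential scattering}, Comm. Math. Phys. 259 (2005).
\bibitem{Has} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of
Math. 171 (2010).
\bibitem{GH} S. Gomes, A. Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian
systems}, J. Eur. Math. Soc. 24 (2022).
\bibitem{Gu} V. Guillemin, \emph{Wave-trace invariants}, Duke Math. J. 83 (1996).
\bibitem{Ze} S. Zelditch, \emph{Wave invariants at elliptic closed geodesics}, Geom. Funct. Anal.
7 (1997); arXiv:math/0002036.
\bibitem{KT} W. Klingenberg, F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann.
197 (1972).
\bibitem{An} D. V. Anosov, \emph{On generic properties of closed geodesics}, Math. USSR-Izv. 21
(1983).
\bibitem{CM} G. Contreras, M. Mazzucchelli, \emph{Proof of the $C^2$-stability conjecture for
geodesic flows of closed surfaces}, arXiv:2109.10704.
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
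\bibitem{HoI} L. H\"ormander, \emph{The analysis of linear partial differential operators},
vol. I, Springer, 1983.
\end{thebibliography}
\end{document}
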